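\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\Bc{{\mathcal B}}
\def\Fc{{\mathcal F}}
\def\Gc{{\mathcal G}}
\def\Kc{{\mathcal K}}
\def\Mc{{\mathcal M}}
\def\Pc{{\mathcal P}}
\def\Rc{{\mathcal R}}
\def\Tc{{\mathcal T}}
\def\Kf{{\mathfrak K}}
\def\eps{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[Collapse and criticality at finite noise]{Collapse and criticality at finite noise in monitored quantum chains}
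\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A long monitored quantum chain is expected to collapse as soon as the measurement rate exceeds a critical value, and to be correlated on all scales at that value.

We prove a dichotomy which holds at every rate, for Born probabilities and for every local dimension. Either the conditional correlation across space-time rectangles stays above a universal constant at all scales, or it decays exponentially. In the second case the chain purifies in logarithmic time and obeys an area law. Hence the collapsed phase is open, correlations persist on all scales at its boundary, and its finite-size correlation length diverges there with exponent $\nu\geq 1$. The dichotomy holds for arbitrary planar networks of independent entangled states and local measurements.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
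\hrule
\tableofcontents
\hrule

\section{Introduction and motivations}

Consider $N$ quantum systems with $q\geq2$ levels, placed on the ring $\Z_N$ with $N$ even, and the It\^o equation
\begin{align}
\label{eq:sme}
d\rho_t = \ & \gamma\sum_{x\in\Z_N}\Big(O_x\rho_tO_x-\tfrac12\{O_x^2,\rho_t\}\Big)dt\\
& +\sqrt\gamma\sum_{x\in\Z_N}\Big(\{O_x,\rho_t\}-2\tr(O_x\rho_t)\rho_t\Big)dW^x_t \nonumber
\end{align}
for their density matrix. Here $O_x$ is a copy at $x$ of a Hermitian matrix $O$ with simple spectrum, and the $W^x$ are independent Wiener processes. The equation describes the continuous measurement of every $O_x$ at rate $\gamma$. We are interested in the range of finite $\gamma$ for which the measurement wins against an interaction, uniformly in $N$.

\medskip

{\bf Guiding example from monitored chains:}
For a single qubit and $O=\mathrm{diag}(\frac12,0)$, the population of the first level solves $dX=\sqrt\gamma X(1-X)dW$. Bernardin, Chetrite, Chhaibi, Najnudel and Pellegrini \cite{BCC} let this noise compete with a drift. They proved that, as $\gamma\to\infty$, the solution collapses onto a jump process decorated with spikes. The convergence to a jump process was extended to all finite dimensions in \cite{BBC}. In both works the system is fixed before $\gamma$ is sent to infinity.

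In a chain, the competitor of the noise is the growth of entanglement. The standard model is the following. At each integer time $t\geq0$, independent Haar distributed unitaries, called gates, are applied to the pairs $(x,x+1)$ with $x+t$ even. Between integer times the state follows \eqref{eq:sme}. Simulations of this model and its variants \cite{LCF,SRN,SRS,GH} show two things.
\begin{itemize}
\item[(1)] Above a critical rate independent of $N$, the chain collapses. Mixed states become pure quickly, and the entanglement entropy of intervals stays bounded (the area law).
\item[(2)] At the critical rate, correlations are present on all scales. A correlation length diverges as this rate is approached.
\end{itemize}
This is the measurement-induced phase transition.

\medskip

{\bf The problem:}
The rigorous results known to us hold far from the transition. When each site is measured projectively with probability $p$ per layer, the circuit falls into finite pieces for $p>\frac12$, and the area law follows from percolation \cite{SRN}. For qubits, however, the transition is observed at $p\approx0.17$ \cite{ZGW}. On the other side, McGinley, Ho and Malz \cite{MHM} proved that extensive entanglement survives in related planar models whose local entanglement is large enough.

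The understanding of (2) rests on numerics \cite{ZGW,LCLF} and on replica computations, which reduce to percolation when $q=\infty$ \cite{BCA,JYVL}. Bounds of Harris type on the exponents are discussed in \cite{FDG}, with critical scaling taken as a hypothesis. The same transition is believed to govern the classical simulation of shallow two-dimensional circuits \cite{NLD,WGLS}.

\begin{question}
\
\begin{itemize}
\item Can the whole collapsed phase be characterized, without assuming that the noise is large? Is it stable under perturbations?
\item Must correlations be present on all scales where this phase ends?
\end{itemize}
\end{question}

For percolation, both questions are answered by the finite-size criterion: if rectangles of one size are crossed with small enough probability, then connections decay exponentially \cite[Chapter 5]{Kes}. For Gibbs measures there are the constructive criteria of \cite{DS,OP}. These arguments use positivity of the weights, or bounds which are uniform in the configuration. A quantum trajectory offers neither. It is a sum of complex amplitudes with no lower bound on its norm, and this norm is also the density of the disorder.

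\medskip

{\bf The results:}
We prove a finite-size criterion for quantum trajectories. The crossing probability is replaced by $\chi(L)$, the mean correlation between two opposite sides of a space-time rectangle of thickness $L$, given the measurement record inside it. Theorem \ref{thm:main} gives a universal $\delta>0$ such that
$$ \textrm{either } \ \chi(L)>\delta \ \textrm{ for all } L, \qquad \textrm{or } \ \chi \textrm{ decays exponentially.} $$
In the second case we obtain purification in time $O(\log N)$, exponential clustering and the area law. The theorem concerns general planar networks. It needs no symmetry, no stabilizer structure and no small coupling constant, and $\delta$ does not depend on $q$.

In the last section we return to the guiding example. Theorem \ref{thm:chain} gives a finite rate $\gamma_c$ such that the chain collapses for all $\gamma>\gamma_c$, while $\chi(L)>\delta$ for all $L$ at $\gamma_c$. If $\gamma_c>0$, the correlation length diverges at least like $(\gamma-\gamma_c)^{-1}$. We check that $\gamma_c>0$ for $q\geq19$ by adapting the argument of \cite{MHM}.

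\section{Main setup and statements}

\subsection{Measured networks and their crossing function}

A \emph{plaquette} is the set of four corners of a unit square of $\Z^2$. A \emph{leg} is a pair $(p,v)$, where $p$ is a plaquette and $v\in p$. It is located at the site $v$ and carries a Hilbert space $H_{p,v}$ of dimension at most $q$. A \emph{measured network} consists of the following data.
\begin{itemize}
\item For each plaquette $p$, a unit vector $\phi_p\in L^2\big(\Omega_p;\bigotimes_{v\in p}H_{p,v}\big)$. This is a random pure state of its four legs.
\item For each site $v$, a measurable family of linear forms $m_v(y)$, $y\in\Omega_v$, on $\bigotimes_{p\ni v}H_{p,v}$, such that $\int|m_v(y)h|^2dy=\|h\|^2$ for all $h$. This is a rank-one measurement of the legs located at $v$.
\end{itemize}
The $\Omega$'s are $\sigma$-finite measure spaces, and all their measures are written $dy$. If the data are periodic in the first coordinate with period $N$, they also define a network on $\Z_N\times\Z$.

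Let $\Lambda$ be a finite set of sites. Let $\Pc(\Lambda)$ be the set of plaquettes which meet $\Lambda$, and let $\partial\Lambda$ be the set of their corners outside $\Lambda$. The legs of these plaquettes located in $\partial\Lambda$ are called \emph{open}. A \emph{record} $y$ consists of one point $y_p\in\Omega_p$ for each $p\in\Pc(\Lambda)$ and one point $y_v\in\Omega_v$ for each $v\in\Lambda$. It defines a vector on the open legs,
$$ \Psi_\Lambda(y):=\Big(\bigotimes_{v\in\Lambda}m_v(y_v)\Big)\bigotimes_{p\in\Pc(\Lambda)}\phi_p(y_p) \ . $$
The \emph{Born probability} is $\P_\Lambda(dy):=\|\Psi_\Lambda(y)\|^2dy$, and the conditional state is $\psi_\Lambda:=\Psi_\Lambda/\|\Psi_\Lambda\|$. For a set of sites $A$, we write $\rho_A$ for the marginal of $\psi_\Lambda$ on the open legs located in $A$. For disjoint $A$ and $B$, we set
$$ \kappa_\Lambda(A,B):=\E_\Lambda\,\|\rho_{A\cup B}-\rho_A\otimes\rho_B\|_1\ \in[0,2] \ . $$

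A \emph{strip} of thickness $L$ is a union of $L$ consecutive rows, or of $L$ consecutive columns, of $\Z^2$. Its \emph{shores} $A_-$ and $A_+$ are the two half-planes of its complement. A \emph{bar} of thickness $L$ is a rectangle which spans such a strip from shore to shore and has length between $L$ and $30L$. The \emph{crossing function} is
$$ \chi(L):=\sup\big\{\kappa_R(A_-,A_+) \ | \ R \textrm{ a bar of thickness } L\big\} \ . $$
We say that the network is \emph{collapsed} if $\chi(L)\to0$ as $L\to\infty$. Its \emph{correlation length} is
$$ \xi:=\inf\big\{s>0 \ | \ \chi(\ell)\leq30\,e^{-\ell/s}\textrm{ for all }\ell\geq1\big\}\in[0,\infty] \ . $$

\subsection{Main result}
The letters $C$ and $c$ denote positive universal constants, which may change from line to line. We write $S(\rho)=-\tr\rho\log\rho$.

\begin{thm}[Main Theorem]
\label{thm:main}
There is a universal constant $\delta\in(0,1)$ with the following property. Consider a measured network such that $\chi(L)\leq\delta$ for one integer $L\geq1$.
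\begin{itemize}
\item For all $\ell\geq1$,
\begin{align}
\label{eq:decay}
\chi(\ell)\leq30\,e^{-\ell/(30L)} \ .
\end{align}
\item Let $N,T\geq45L$. Let $\Lambda$ be the frame $[1-T,N+T]^2\setminus[1,N]^2$ or, if $N$ is a period, the cylinder $\Z_N\times[1,T]$. The two components $A,B$ of $\partial\Lambda$ satisfy
\begin{align}
\label{eq:pure}
\kappa_\Lambda(A,B)\leq C\,|\partial\Lambda|\,e^{-cT/L} \ .
\end{align}
\item In the case of the cylinder, let $I$ be an arc of $\Z_N$. Let $A$ be the set of sites with abscissa in $I$, and $B_r$ the set of sites with abscissa at distance more than $r\geq0$ from $I$. Then
\begin{align}
\label{eq:area}
\kappa_\Lambda(A,B_r)\leq Ce^{-cr/L} \qquad\textrm{and}\qquad \E_\Lambda\, S(\rho_A)\leq CL\log q \ .
\end{align}
\end{itemize}
\end{thm}

\begin{rmk}[Explanations]
\label{rmk:expl}
By \eqref{eq:decay}, three conditions are equivalent: the network is collapsed; $\chi(L)\leq\delta$ for some $L$; and $\xi<\infty$. When they hold, the integer $L=\lfloor\xi\log(60/\delta)\rfloor+1$ satisfies
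\begin{align}
\label{eq:Lxi}
L\leq C(1+\xi) \qquad\textrm{and}\qquad \chi(L)\leq\delta/2 \ .
\end{align}
When they fail, Pinsker's inequality shows that for every $L$ there is a bar of thickness $L$ whose shores have mean mutual information at least $\delta^2/2$.

For a chain, the second coordinate is time. The top of the cylinder is the chain, and the bottom is a reference system which purifies the initial state. Thus \eqref{eq:pure} is purification and \eqref{eq:area} contains the area law. For the frame, \eqref{eq:pure} is a form of the short-range measurement-induced entanglement considered in \cite{WGLS}.
\end{rmk}

\begin{corollary}[Stability and divergence of the correlation length]
\label{cor:stable}
Consider two networks on the same spaces, with $\|\phi_p-\phi'_p\|\leq\eps$ for all $p$ and $\|m_v-m'_v\|\leq\eps'$ for all $v$, the latter as operators into $L^2(\Omega_v)$. Then
\begin{align}
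\label{eq:lip}
|\chi(L)-\chi'(L)|\leq64L\eps+240L^2\eps' \ .
\end{align}
In particular, the set of collapsed networks is open. If $\eps'=0<\eps$ and the second network is not collapsed, then the first one satisfies $1+\xi\geq c/\eps$.
\end{corollary}

\subsection{Further remarks}
The last bound is the inequality $\nu\geq2/d$ of Chayes, Chayes, Fisher and Spencer \cite{CCFS}, with $d=2$. The estimate \eqref{eq:lip} is a Hilbert space version of their argument. The Main Theorem is what turns it into a statement about the boundary of a phase.

Let us also say what is not proved. The value of $\delta$ given by the proof is far too small for numerical use. The length $\xi$ is defined through finite rectangles with open boundaries, in the spirit of \cite{CCFS}, and we do not compare it with decay rates in infinite volume. We do not identify the entanglement of networks which are not collapsed. In particular we prove neither a logarithmic law at the critical point nor uniqueness of the transition. Finally, the proof uses that the boundary of a box is a circle, so it is restricted to planar networks.

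\section{Proof of the Main Theorem \ref{thm:main}}

Throughout this section $\chi(L)\leq\delta<1$. The value of $\delta$ is fixed in Subsection \ref{sub:majority}. There are three ideas.
\begin{itemize}
\item We measure disjoint boxes first. Each leaves a state on a circle. After tensoring it with its complex conjugate, this state can be cut into independent arcs, with an error that does not depend on the dimension (Subsections \ref{sub:faces} and \ref{sub:corridors}).
\item We expand two copies of the unnormalized vector in the errors. A quantity which is quadratic in this vector carries exactly the Born weight, so we never divide by an amplitude (Subsection \ref{sub:expansion}).
\item Two regions are uncorrelated if exchanging the copies on one of them can be undone without touching either. We undo it by a majority vote (Subsection \ref{sub:majority}).
\end{itemize}
Treating faces, edges and vertices in turn follows the block decimation of \cite{OP}. Undoing a short-range entangled state with its conjugate is an idea from the theory of invertible phases, usually attributed to Kitaev. See \cite{Sop} for the role of canonical purifications there.

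\subsection{Additional notation and tools}

Let $X\geq0$ be an operator on a finite-dimensional tensor product, and let $A,B$ be disjoint groups of factors. With subscripts denoting marginals, set
$$ D_{A,B}(X):=\Big\|X_{AB}-\frac{X_A\otimes X_B}{\tr X}\Big\|_1 \ , \qquad D_{A,B}(0):=0 \ . $$
For a vector we write $D_{A,B}(\Phi):=D_{A,B}(|\Phi\rangle\langle\Phi|)$. Thus $\kappa_\Lambda(A,B)=\int D_{A,B}(\Psi_\Lambda)\,dy$. We use four properties.
\begin{itemize}
\item[(D1)] $|D_{A,B}(X)-D_{A,B}(X')|\leq4\|X_{AB}-X'_{AB}\|_1$. Indeed, the differential of $X_A\otimes X_B/\tr X$ is a sum of three contractions for the trace norm. By the Cauchy--Schwarz inequality, unit vectors $\Phi,\Phi'$ of an $L^2$ space then satisfy $|\int D_{A,B}(\Phi)-\int D_{A,B}(\Phi')|\leq8\|\Phi-\Phi'\|$.
\item[(D2)] $D_{A,B}$ does not increase when one channel is applied to $A$ and another to $B$.
\item[(D3)] For states, $D_{AA',BB'}(\rho\otimes\rho')\leq D_{A,B}(\rho)+D_{A',B'}(\rho')$.
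\item[(D4)] Let $\psi\in H_A\otimes H_E\otimes H_B$ be a unit vector with $\dim H_E\leq k$, and let $\lambda_1\geq\lambda_2\geq\dots$ be the eigenvalues of $\rho_A$. Then $\sum_{i>k}\lambda_i\leq D_{A,B}(\psi)$. Indeed, the support projector $\Pi$ of $\rho_{AB}$ has rank at most $k$, so $1-D_{A,B}(\psi)\leq\tr\Pi(\rho_A\otimes\rho_B)\leq\lambda_1+\dots+\lambda_k$.
\end{itemize}

We also need two classical results. The first is Uhlmann's theorem \cite{Uhl}, combined with the inequality of \cite{FvdG}. If two unit vectors of $H_1\otimes H_2$ have marginals on $H_1$ within $\eps$ in trace norm, then a unitary of $H_2$ maps the first vector to within $\sqrt\eps$ of the second. The other is the Powers--St\o rmer inequality \cite{PS}: $\|\sqrt X-\sqrt{X'}\|_2^2\leq\|X-X'\|_1$ for $X,X'\geq0$.

We identify Hilbert--Schmidt operators on $H$ with vectors of the \emph{doubled} space $H\otimes\overline H$. For a state $\rho$, the operator $\sqrt\rho$ is then a unit vector. It equals $\psi\otimes\overline\psi$ if $\rho=|\psi\rangle\langle\psi|$.

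\begin{lemma}
\label{lem:split}
Let $\psi\in H_A\otimes H_E\otimes H_B$ be a unit vector with $D_{A,B}(\psi)\leq\eps$. There are an isometry $V:H_E\to\Kc\otimes\Kc'$ and unit vectors $\alpha\in H_A\otimes\Kc$, $\beta\in\Kc'\otimes H_B$ such that $\|V\psi-\alpha\otimes\beta\|\leq\sqrt\eps$. There is also a channel $\Rc$ from $E$ to $AE$ such that $\|\Rc(\rho_{EB})-|\psi\rangle\langle\psi|\|_1\leq4\sqrt\eps$.
\end{lemma}
\begin{proof}
Let $\alpha$ and $\beta$ purify $\rho_A$ and $\rho_B$, with $\Kc\otimes\Kc'$ large enough to contain $H_E$, and apply Uhlmann's theorem. The channel $\Rc$ applies $V$, discards $\Kc$, prepares $\alpha$, and applies a channel which is a left inverse of $V\cdot V^*$. Replacing $A\Kc$ by $\alpha$ fixes the state $\alpha\otimes\beta$. So it moves the state $V\psi$ by at most $4\sqrt\eps$ in trace norm.
\end{proof}

The hypothesis enters only through the next lemma.

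\begin{lemma}
\label{lem:screen}
If a strip of thickness $L$ intersects a finite set $\Lambda\subset\Z^2$ exactly in a bar $R$, then $\kappa_\Lambda(A_-,A_+)\leq4\delta$.
\end{lemma}
\begin{proof}
Let $X_R$ and $X_\Lambda$ be the marginals of $|\Psi_R\rangle\langle\Psi_R|$ and $|\Psi_\Lambda\rangle\langle\Psi_\Lambda|$ on the two shores. No plaquette meets both shores. Hence
$$ X_\Lambda(y_R,y_-,y_+)=\big(\mathcal I_-(y_-)\otimes\mathcal I_+(y_+)\big)X_R(y_R) \ . $$
Here $\mathcal I_\pm$ adds the plaquettes of $\Pc(\Lambda)\setminus\Pc(R)$ which meet $A_\pm$, traces out their legs located in the strip, and measures $\Lambda\cap A_\pm$. These maps are completely positive and their integrals preserve the trace. Therefore $\int\|(\mathcal I_-\otimes\mathcal I_+)Y\|_1dy_-dy_+\leq\|Y\|_1$ for Hermitian $Y$. They also send product operators to product operators, on which $D_{A_-,A_+}$ vanishes. By (D1), $\int D_{A_-,A_+}(X_\Lambda)dy_-dy_+\leq4D_{A_-,A_+}(X_R)$. Integrate over $y_R$.
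\end{proof}

\subsection{Coarse graining space and time}
\label{sub:grid}

A \emph{grid} is a family of rows and columns, called lines, such that consecutive parallel lines are separated by at least $7L$ and at most $14L$ sites. On a cylinder we require at least three vertical lines. The intersections of lines are the \emph{vertices}. The segments of lines strictly between consecutive vertices are the \emph{edges}. The remaining rectangles are the \emph{faces}. Each plaquette meets exactly one face.

Every integer larger than $7L$ is a sum of integers of $[7L+1,14L+1]$. So a gap of $\ell\geq7L$ sites between two lines can be subdivided into $m$ admissible gaps, and then
\begin{align}
\label{eq:m}
\ell/(15L)\leq m\leq\ell/(7L) \ .
\end{align}

Let $\Fc$ be a finite set of faces. From now on we only consider the edges and vertices of these faces. An edge is \emph{inner} if both its faces are in $\Fc$, and a vertex is inner if its four faces are. The others are \emph{boundary} edges and vertices. The \emph{grid domain} $\Lambda$ is the union of the faces of $\Fc$, the inner edges and the inner vertices. Then $\Pc(\Lambda)$ is the disjoint union of the $\Pc(f)$, $f\in\Fc$, and $\partial\Lambda$ is the union of the boundary edges and vertices. The frames and cylinders of the theorem are grid domains, and so are bars of thickness at least $7L$.

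Number the sites of an edge from $1$ to $a$, from left to right or from bottom to top. We distinguish
\begin{itemize}
\item two \emph{zones}, $(0,3L]$ and $(a-3L,a]$;
\item two \emph{windows}, $(L,2L]$ and $(a-2L,a-L]$, in the middle of the zones;
\item the \emph{corridor} $(3L,4L]$, which is disjoint from the zones;
\item the \emph{side arc} $(L,a-L]$.
\end{itemize}
For a face $f$, the circle $\partial f$ contains eight zones and eight windows. It is partitioned into four side arcs and four \emph{corner arcs}.

\subsection{Cutting the state of a face}
\label{sub:faces}

\begin{lemma}
\label{lem:face}
For each face $f$ there are measurable functions $U_f$ and $\tau_f$ of the record $y_f$ of $f$ with the following properties. The operator $U_f$ is a tensor product of unitaries on the eight doubled zones. The vector $\tau_f$ is a tensor product of unit vectors on the eight doubled arcs. Moreover
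$$ \eps_f:=\|U_f(\psi_f\otimes\overline{\psi_f})-\tau_f\| \qquad\textrm{satisfies}\qquad \E_f\,\eps_f\leq C\delta^{1/16} \ . $$
\end{lemma}
\begin{proof}
Write $f=[1,a]\times[1,b]$ and $\psi=\psi_f$. Consider the vertical strips with abscissas in $(0,L]$, $(L,2L]$ and $(2L,3L]$, their mirror images in $f$, and the six analogous horizontal strips. Let $\eps\leq24$ be the sum of $D_{A_-,A_+}(\psi)$ over these twelve strips. By Lemma \ref{lem:screen}, $\E_f\,\eps\leq48\delta$.

We choose $(U_f,\tau_f)$ to minimize $\eps_f$. This is a minimum of a continuous function over a compact set, so the choice can be made measurable. By Jensen's inequality, it suffices to show that the minimum is at most $C\eps^{1/16}$.

\medskip
{\bf Step 1: a window is uncorrelated with the complement of its zone.}
By symmetry, consider the window $M=(L,2L]\times\{b+1\}$ and its zone $Z=(0,3L]\times\{b+1\}$. Let $F$ consist of the sites of $\partial f\setminus Z$ outside the row $0$. All of them have abscissa $0$ or larger than $3L$. The vertical strips $(0,L]$ and $(2L,3L]$ therefore show that $\rho_{M\cup F}$ is within $2\eps$ of a product $\rho_M\otimes\sigma$.

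Now apply Lemma \ref{lem:split} to the horizontal strip $(0,L]$. Here $A$ is the row $0$, and $E$ is the part of $\partial f$ inside the strip, so that $E\subset F$. The channel $\Rc$ does not act on $Z$. It maps $\rho_{M\cup F}$ to within $4\sqrt\eps$ of $\rho_{M\cup(\partial f\setminus Z)}$, and it maps $\rho_M\otimes\sigma$ to a product. By (D1),
\begin{align}
\label{eq:window}
D_{M,\partial f\setminus Z}(\psi)\leq C\eps^{1/2} \ .
\end{align}

\medskip
{\bf Step 2: removing the windows.}
Let $M_i\subset Z_i$, $1\leq i\leq8$, be the windows and zones. Let $\rho^{(i)}$ be obtained from $|\psi\rangle\langle\psi|$ by tracing out $M_1,\dots,M_i$. Fix a unit vector $o_i$ on each doubled $M_i$.

Apply Lemma \ref{lem:split} with $A=M_i$, $E=Z_i\setminus M_i$ and $B=\partial f\setminus Z_i$, using \eqref{eq:window}. Let $\alpha'$ be the marginal of $\alpha$ on $\Kc$. Let $\beta'$ be obtained from $|\beta\rangle\langle\beta|$ by tracing out $M_1,\dots,M_{i-1}$. Then
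$$ \big\|V\rho^{(i-1)}V^*-|\alpha\rangle\langle\alpha|\otimes\beta'\big\|_1\leq C\eps^{1/4} \ , \qquad \big\|V\rho^{(i)}V^*-\alpha'\otimes\beta'\big\|_1\leq C\eps^{1/4} \ . $$
By the Powers--St\o rmer inequality, the vectors $(V\otimes\overline V)\sqrt{\rho^{(i-1)}}$ and $(V\otimes\overline V)\sqrt{\rho^{(i)}}$ are within $C\eps^{1/8}$ of
$$ (\alpha\otimes\overline\alpha)\otimes\sqrt{\beta'} \qquad\textrm{and}\qquad \sqrt{\alpha'}\otimes\sqrt{\beta'} $$
respectively. These two vectors have the same marginal on the doubled legs outside $Z_i$, since all such legs belong to the factor $\sqrt{\beta'}$. The isometry $V\otimes\overline V$ does not change that marginal. By Uhlmann's theorem, there is a unitary $U_i$ on the doubled $Z_i$ with
$$ \Big\|U_i\sqrt{\rho^{(i-1)}}-\sqrt{\rho^{(i)}}\otimes o_i\Big\|\leq C\eps^{1/16} \ . $$
The zones are disjoint. Hence $U_1\otimes\dots\otimes U_8$ maps $\psi\otimes\overline\psi=\sqrt{\rho^{(0)}}$ to within $C\eps^{1/16}$ of $\sqrt{\rho^{(8)}}\otimes o_1\otimes\dots\otimes o_8$.

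\medskip
{\bf Step 3: factorization.}
The windows form the intersection of $\partial f$ with four of the twelve strips. These four strips separate the rest of $\partial f$ into eight pieces. Seven successive cuts, each costing at most $\eps$, show that $\rho^{(8)}$ is within $7\eps$ of the product of its marginals on the pieces. So $\sqrt{\rho^{(8)}}$ is within $\sqrt{7\eps}$ of a product of unit vectors. Each arc is a piece, or the union of a piece and two windows. This concludes the proof.
\end{proof}

\subsection{Cutting the corridors}
\label{sub:corridors}

The records $y=(y_f)_{f\in\Fc}$ are now sampled independently with laws $\P_f$, and $\E$ is the corresponding expectation. At a site $v\in\Lambda$ outside the faces, we apply to the doubled legs the form $m_v(z_v)\otimes\overline{m_v(z'_v)}$, with two separate outcomes $z_v$ and $z'_v$. This \emph{doubled measurement} is an isometry into $L^2(\Omega_v^2)$.

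Let $e$ be an inner edge, with faces $f,f'$ and endpoints $u,u'$. Let $J_e$ be the doubled measurement of its corridor, and let $\tau_{f,e},\tau_{f',e}$ be the factors of $\tau_f,\tau_{f'}$ on its side arc. For given outcomes, put
$$ \zeta_e:=J_e(\tau_{f,e}\otimes\tau_{f',e})\in H_{e,u}\otimes H_{e,u'} \ . $$
The space $H_{e,u}$ gathers the doubled legs of the side arc which lie on the same side of the corridor as $u$, and likewise for $u'$. Let $\Pi_e$ be the projector on a unit product vector of maximal overlap with $\zeta_e$, chosen measurably. Set
$$ \eps_e^2:=\int\|(1-\Pi_e)\zeta_e\|^2\,dz\,dz'\leq1 \ , $$
where the integral is over the outcomes in the corridor. This is a function of $(y_f,y_{f'})$.

\begin{lemma}
\label{lem:corridor}
We have $\E\,\eps_e^2\leq C\delta^{1/16}$.
\end{lemma}
\begin{proof}
Let $\Lambda_e$ be the union of $f$, $f'$ and the corridor. On a cylinder, $\Lambda_e\cup\partial\Lambda_e$ lifts to the plane. Consider the strip perpendicular to $e$ which meets $e$ in the corridor, and write $D$ for $D_{A_-,A_+}$. The strip intersects $\Lambda_e$ in a bar of length at most $28L+1$. Let $\Xi_e(z)$ be the result of measuring the corridor in $\psi_f\otimes\psi_{f'}$. Lemma \ref{lem:screen} gives $\E\int D(\Xi_e(z))dz\leq4\delta$. By (D3),
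$$ \E\int D\Big(J_e\big(\psi_f\otimes\overline{\psi_f}\otimes\psi_{f'}\otimes\overline{\psi_{f'}}\big)\Big)\,dz\,dz'\leq8\delta \ . $$
Each zone of $f$ or $f'$ lies in one shore. So $U_f$ and $U_{f'}$ commute with $J_e$ and do not change $D$. By (D1) and Lemma \ref{lem:face},
$$ \E\int D\big(J_e(\tau_f\otimes\tau_{f'})\big)\,dz\,dz'\leq8\delta+8\,\E(\eps_f+\eps_{f'})\leq C\delta^{1/16} \ . $$
The vector $J_e(\tau_f\otimes\tau_{f'})$ is the product of $\zeta_e$ and a unit vector on the other arcs. By (D2) the same bound holds for $D(\zeta_e)$. Finally $\|(1-\Pi_e)\zeta_e\|^2\leq D(\zeta_e)$, by (D4) with $k=1$.
\end{proof}

\subsection{Expansion of two copies}
\label{sub:expansion}

We assign to a vertex each doubled leg which is not in the corridor of an inner edge. A corner arc goes to its vertex, and $H_{e,u}$ goes to $u$. The side arc of a boundary edge goes to one of its endpoints, chosen arbitrarily.

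A zone of an inner edge is entirely assigned to one vertex. So are the legs at any site of $\Lambda$ outside the faces and corridors. We can thus define an operation $J_u$ on the legs assigned to $u$. It first undoes the unitaries of the zones of inner edges assigned to $u$. It then performs the doubled measurement at the sites of $\Lambda$ assigned to $u$. For fixed $y$, it is an isometry into a space of $L^2$ functions with values in $G_u$, the space of doubled open legs assigned to $u$. If $u$ is inner, then $G_u=\mathbb C$.

Let $z,z'$ now denote all the outcomes outside the faces, and let $\mu:=\bigotimes_f\P_f(dy_f)\otimes dz\otimes dz'$. Define
\begin{align}
\label{eq:Phi}
\Phi(y,z,z'):=\Big(\bigotimes_uJ_u\Big)\Big(\bigotimes_{e\textrm{ inner}}J_e\Big)\bigotimes_{f\in\Fc}U_f(\psi_f\otimes\overline{\psi_f})\ \in\ \bigotimes_uG_u \ .
\end{align}
For $A\subset\partial\Lambda$, let $\widehat A$ be the set of endpoints of the closed edges which meet $A$.

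\begin{lemma}
\label{lem:compare}
If $\widehat A$ and $\widehat B$ are disjoint, then $\kappa_\Lambda(A,B)\leq\int D_{\widehat A,\widehat B}(\Phi)\,d\mu$.
\end{lemma}
\begin{proof}
Let $\Xi(z)$ be the result of measuring the inner edges and vertices in $\bigotimes_f\psi_f$. Then $\int\|\Xi(z)\|^2dz=1$ and $\kappa_\Lambda(A,B)=\E\int D_{A,B}(\Xi(z))dz$. By construction, $\Phi$ is the image of $\Xi(z)\otimes\overline{\Xi(z')}$ under the unitaries of the zones of boundary edges. The legs located in $A$, and those of any zone which meets $A$, are assigned to $\widehat A$. The same holds for $B$. The other zones do not affect the marginal on $A\cup B$. By (D2),
$$ D_{A,B}(\Xi(z))\,\|\Xi(z')\|^2\leq D_{\widehat A,\widehat B}(\Phi) \ . $$
It remains to integrate.
\end{proof}

A \emph{cell} is a face of $\Fc$ or an inner edge. Two cells are adjacent if they share a vertex. A cell has at most $20$ neighbours, and a vertex belongs to at most $8$ cells. The connected components of a set of cells are its \emph{clusters}.

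Let $\Pi_f$ be the projector on $\tau_f$, so that each cell $g$ has a projector $\Pi_g$. Let $\Bc$ and $\Gc$ be disjoint sets of cells, called bad and good. Define $\Phi[\Bc,\Gc]$ by inserting in \eqref{eq:Phi} the operator $1-\Pi_g$ for $g\in\Bc$ and the operator $\Pi_g$ for $g\in\Gc$. They are inserted just after $U_f$ for a face, and just after $J_e$ for an edge. Nothing is inserted for the other cells. Define also, pointwise in $(y,z,z')$,
$$ \Theta[\Bc,\Gc]:=\sum_{\Bc_1\cup\Bc_2=\Bc}\Phi\big[\Bc_1,\Gc\cup(\Bc\setminus\Bc_1)\big]\otimes\Phi\big[\Bc_2,\Gc\cup(\Bc\setminus\Bc_2)\big] \ . $$
This amounts to inserting in $\Phi\otimes\Phi$ the operator $1-\Pi_g\otimes\Pi_g$ on $\Bc$ and the operator $\Pi_g\otimes\Pi_g$ on $\Gc$. With $\Theta_\Bc:=\Theta[\Bc,\Bc^c]$, we thus have $\Phi\otimes\Phi=\sum_\Bc\Theta_\Bc$.

\begin{lemma}
\label{lem:small}
Let $\eta\in(0,1)$. The following holds if $\delta$ is small enough, depending only on $\eta$. If both faces of every edge of $\Bc$ belong to $\Bc\cup\Gc$, then
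$$ \int\|\Theta[\Bc,\Gc]\|\,d\mu\leq(3\eta)^{|\Bc|} \ . $$
\end{lemma}
\begin{proof}
Let $\Bc'$ consist of the faces of $\Bc$ and of the edges of $\Bc$ with both faces in $\Gc$. Every other edge of $\Bc$ borders a face of $\Bc$, so $|\Bc'|\geq|\Bc|/5$.

Fix $y$. A bad face contributes a vector of norm at most $1\wedge\eps_f$. A good face contributes $\tau_f$ times a scalar of modulus at most $1$. For an edge $e\in\Bc'$, the vector $(1-\Pi_e)\zeta_e$ therefore appears as a tensor factor before the $J_u$ are applied. All the other operations are contractions of $L^2$ spaces. Hence
$$ \int\|\Phi[\Bc,\Gc]\|^2dz\,dz'\leq\prod_{g\in\Bc'}(1\wedge\eps_g)^2 \ . $$
Each $\eps_g$ depends on the records of one or two faces, and shares a record with at most $8$ others. So $\Bc'$ contains at least $|\Bc|/45$ cells whose $\eps_g$ are independent. By Lemmas \ref{lem:face} and \ref{lem:corridor}, $\E(1\wedge\eps_g)^2\leq\eta^{90}$ for small $\delta$. This gives $\|\Phi[\Bc,\Gc]\|_{L^2(\mu)}\leq\eta^{|\Bc|}$.

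This bound applies to both factors in each of the $3^{|\Bc|}$ terms of $\Theta[\Bc,\Gc]$. Since $|\Bc_1|+|\Bc_2|\geq|\Bc|$, the Cauchy--Schwarz inequality concludes the proof.
\end{proof}

Let $S_u$ exchange the two factors of $G_u\otimes G_u$. It is the identity if $u$ is inner. Given $\Bc$, we partition the vertices into \emph{blocks}: the vertex sets of the clusters of $\Bc$, and singletons.

\begin{lemma}
\label{lem:swap}
For each block $Y$ of $\Bc$, we have $\big(\prod_{u\in Y}S_u\big)\Theta_\Bc=\Theta_\Bc$.
\end{lemma}
\begin{proof}
Fix $(y,z,z')$ and consider $\Phi[\Bc_1,\Bc_1^c]$ for $\Bc_1\subset\Bc$. A face of $\Bc$ has all its vertices in one block. A face outside $\Bc$ contributes a fixed multiple of the product vector $\tau_f$. Its corner arcs, and its side arcs on boundary edges, are each assigned to a single vertex.

Let $e$ be an inner edge. If $e$ or one of its faces is in $\Bc$, both endpoints of $e$ are in one block. We attribute the legs of its side arc and the operations on them to this block. Otherwise $e$ contributes $\Pi_e\zeta_e$, which is a fixed product vector of $H_{e,u}\otimes H_{e,u'}$.

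It follows that $\Phi[\Bc_1,\Bc_1^c]=s\bigotimes_Y\Phi_Y(\Bc_1\cap\Gamma_Y)$. Here $s$ is a scalar independent of $\Bc_1$, the set $\Gamma_Y$ is the cluster of $Y$ (empty for a singleton), and $\Phi_Y(\cdot)\in\bigotimes_{u\in Y}G_u$. Therefore
$$ \Theta_\Bc=s^2\bigotimes_Y\ \sum_{\Gamma_1\cup\Gamma_2=\Gamma_Y}\Phi_Y(\Gamma_1)\otimes\Phi_Y(\Gamma_2) \ , $$
and each factor is symmetric.
\end{proof}

\subsection{The majority vote}
\label{sub:majority}

Let $A,B\subset\partial\Lambda$ and $n\geq1$. A \emph{height function} is a map $h$ from the vertices to $\{0,\dots,n\}$ which equals $0$ on $\widehat A$, equals $n$ on $\widehat B$, and varies by at most $1$ on the vertices of any face. A connected set of cells is \emph{active} if $h$ is not constant on its boundary vertices. For a boundary vertex $u$, let $d(u)\in[1,\infty]$ be the least size of an active set having $u$ as a vertex.

\begin{proposition}
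\label{prop:key}
There is a universal $\delta\in(0,1)$ such that, if $\chi(L)\leq\delta$, then for every grid domain and every height function,
$$ \kappa_\Lambda(A,B)\leq4\exp\Big(-n+\frac1{300}\sum_{u\textrm{ boundary}}e^{-d(u)}\Big) \ . $$
\end{proposition}
\begin{proof}
Consider the commuting self-adjoint unitaries
$$ P:=\prod_{h(u)=0}S_u \ , \qquad Q_j:=\prod_{0<h(u)<j}S_u \quad(1\leq j\leq n) \ , \qquad Q:=\sgn\Big(\sum_{j=1}^nQ_j\Big) \ , $$
with $\sgn(0)=1$. The operator $Q$ acts neither on $\widehat A$ nor on $\widehat B$. The operator $P$ exchanges the two copies of $\widehat A$ and does not act on $\widehat B$. For a unit vector $\varphi$, consider marginals on the first copy of $\widehat A\cup\widehat B$. That of $\varphi\otimes\varphi$ is $\rho_{\widehat A\widehat B}$, and that of $PQ(\varphi\otimes\varphi)$ is $\rho_{\widehat A}\otimes\rho_{\widehat B}$. By homogeneity,
\begin{align}
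\label{eq:DPQ}
D_{\widehat A,\widehat B}(\Phi)\leq2\,\|(1-PQ)(\Phi\otimes\Phi)\| \ .
\end{align}

Let $\Kf(\Bc)$ be the family of active clusters of $\Bc$. For a family $\Kf$, write $\|\Kf\|=\sum_{\Gamma\in\Kf}|\Gamma|$. We have $PQ_j=\prod_{h(u)<j}S_u$. By Lemma \ref{lem:swap}, this operator fixes $\Theta_\Bc$ unless some cluster has boundary vertices both in $\{h<j\}$ and in $\{h\geq j\}$. Such a cluster $\Gamma$ is active, and it has this property for at most $|\Gamma|$ values of $j$. If $\|\Kf(\Bc)\|<n/2$, then $\Theta_\Bc$ lies in a subspace on which more than half of the $Q_j$ are equal to $P$. On this subspace $Q=P$, so $(1-PQ)\Theta_\Bc=0$. With \eqref{eq:DPQ} and Lemma \ref{lem:compare}, we get
\begin{align}
\label{eq:badsum}
\kappa_\Lambda(A,B)\leq4\int\Big\|\sum_\Bc F(\Kf(\Bc))\,\Theta_\Bc\Big\|\,d\mu \ , \qquad F(\Kf):=\mathbf 1_{\{\|\Kf\|\geq n/2\}} \ .
\end{align}

Taking norms term by term would lose a factor exponential in the volume. We first sum over the cells away from the clusters that matter. By M\"obius inversion, $F(\Kf)=\sum_{\Kf'\subset\Kf}\widetilde F(\Kf')$, where
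$$ \widetilde F(\Kf):=\sum_{\Kf'\subset\Kf}(-1)^{\#\Kf-\#\Kf'}F(\Kf') \ . $$
This coefficient vanishes if $\|\Kf\|<n/2$ and is bounded by $2^{\#\Kf}$. Hence $|\widetilde F(\Kf)|\leq e^{-n}(2e^2)^{\|\Kf\|}$.

Let $\Kf$ be a family of active sets which are disjoint and pairwise non-adjacent. Let $\Bc_\Kf$ be their union, and $\Gc_\Kf$ the set of the other cells adjacent to it. The condition $\Kf\subset\Kf(\Bc)$ says exactly that $\Bc$ contains $\Bc_\Kf$ and avoids $\Gc_\Kf$. Therefore
$$ \sum_\Bc F(\Kf(\Bc))\,\Theta_\Bc=\sum_\Kf\widetilde F(\Kf)\,\Theta[\Bc_\Kf,\Gc_\Kf] \ . $$
Lemma \ref{lem:small} applies to each term, and \eqref{eq:badsum} gives
$$ \kappa_\Lambda(A,B)\leq4e^{-n}\sum_\Kf(6e^2\eta)^{\|\Kf\|}\leq4\exp\Big(-n+\sum_{\Gamma\textrm{ active}}(6e^2\eta)^{|\Gamma|}\Big) \ . $$
By walking around a spanning tree, one sees that at most $8\cdot400^k$ connected sets of $k$ cells have a given vertex. The last sum is thus at most
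$$ \sum_{u\textrm{ boundary}}\ \sum_{k\geq d(u)}8\,(2400e^2\eta)^k \ . $$
For a small universal $\eta$, the inner sum is at most $e^{-d(u)}/300$. We fix such an $\eta$, and then fix $\delta$ by Lemma \ref{lem:small}.
\end{proof}

\subsection{Proof of Eqs. \texorpdfstring{\eqref{eq:decay}, \eqref{eq:pure} and \eqref{eq:area}}{(2.1), (2.2) and (2.3)}}
\

\medskip
{\bf Bars.} If $\ell<45L$, the right side of \eqref{eq:decay} exceeds $2$. Otherwise a bar of thickness $\ell$ is a grid domain. By \eqref{eq:m}, it is $m\geq\ell/(15L)\geq3$ faces thick and at most $65m$ faces long. Number the lines parallel to the shores from $0$ to $m$. Set $n=m-2$, and on the line $i$ set
\begin{align}
\label{eq:h}
h=\min\big(n,\max(0,i-1)\big) \ .
\end{align}
There are at most $132m$ boundary vertices. Proposition \ref{prop:key} gives the bound $4e^{2-m/2}$, which proves \eqref{eq:decay}.

\medskip
{\bf Frames and cylinders.} Subdivide the width $T$ into $m\geq T/(15L)$ gaps, in the same way on the four sides of a frame. Define $h$ by \eqref{eq:h} with $n=m-2$, where $i$ is the $\ell^\infty$ distance to $A$ counted in steps of the grid. An active set joins the two components of the boundary, so $d(u)\geq m$. If $|\partial\Lambda|e^{-m}\leq1$, the proposition gives $\kappa_\Lambda(A,B)\leq4e^{3-m}$. Otherwise $\kappa_\Lambda(A,B)\leq2\leq2|\partial\Lambda|e^{-m}$. This proves \eqref{eq:pure}.

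\medskip
{\bf Clustering.} We may assume that $r\geq45L$ and that $A$ and $B_r$ are not empty. Let $n=\lfloor r/(15L)\rfloor-2$. Let $\widehat I$ be the set of vertical lines within distance $15L$ of $I$. Let $h$ be the minimum of $n$ and of the number of grid steps to $\widehat I$. Consecutive lines are at distance at most $15L$, so $h$ is a height function for $A\cap\partial\Lambda$ and $B_r\cap\partial\Lambda$.

There are at most $2n$ pairs of consecutive vertical lines with different heights. Every active set has vertices on both lines of such a pair. Each vertical line has two boundary vertices, so
$$ \sum_ue^{-d(u)}\leq4n\sum_{k\in\Z}e^{-|k|}\leq9n \ . $$
Thus $\kappa_\Lambda(A,B_r)\leq4e^{-n/2}$, which is the first part of \eqref{eq:area}.

\medskip
{\bf Area law.} Let $\lambda_1\geq\lambda_2\geq\dots$ be the eigenvalues of $\rho_A$. For an integer $r\geq0$, at most $8r$ open legs lie outside $A\cup B_r$. By (D4) and clustering, $\E_\Lambda\sum_{k>q^{8r}}\lambda_k\leq Ce^{-cr/L}$. The relative entropy of $(\lambda_k)$ with respect to $(6/(\pi k)^2)$ is non-negative. Hence
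$$ S(\rho_A)\leq\log\frac{\pi^2}6+2\sum_k\lambda_k\log k\leq\log\frac{\pi^2}6+16\log q\sum_{r\geq0}\ \sum_{k>q^{8r}}\lambda_k \ . $$
Taking expectations completes the proof of Theorem \ref{thm:main}. \qed

\subsection{Proof of Corollary \ref{cor:stable}}
A bar of thickness $L$ has at most $30L^2$ sites and meets at most $64L^2$ plaquettes. Multiplying each $\phi'_p$ by a constant phase, we may assume that $\langle\phi_p,\phi'_p\rangle\geq\max(0,1-\eps^2/2)$. The tensor products over the plaquettes of the bar then have scalar product at least $1-32L^2\eps^2$. So they are at distance at most $8L\eps$. The measurements are isometries, hence $\|\Psi_R-\Psi'_R\|\leq8L\eps+30L^2\eps'$. Now (D1) gives \eqref{eq:lip}.

If the first network is collapsed, take $L$ as in \eqref{eq:Lxi}. The second network is then collapsed as soon as the right side of \eqref{eq:lip} is at most $\delta/2$. This proves openness, and the bound on $\xi$ when $\xi$ is finite. \qed

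\section{The setup of monitored chains}

We now return to the guiding example. For an integer $t$, we write $\rho_t$ for the state just before the gates of time $t$.

\medskip

{\bf Description of the network:}
The linear form of \eqref{eq:sme} and Girsanov's theorem give its solution over one unit of time \cite{BG}. Set
$$ K(s):=(2\pi)^{-1/4}\exp\Big(-\tfrac14\big(s-2\sqrt\gamma\,O\big)^2\Big) \ , \qquad\textrm{so that}\qquad \int_\R K(s)^2ds=1 \ . $$
With $\mathbf K=\bigotimes_xK(s_x)$, a state $\rho$ is sent to $\mathbf K\rho\mathbf K/\tr(\mathbf K\rho\mathbf K)$, where $(s_x)$ has density $\tr(\mathbf K\rho\mathbf K)$.

We turn the chain into a network by gate teleportation \cite{GC}. Identify a matrix $G$ with the vector $\sum G_{ji}\,e_i\otimes e_j$, whose factors are called input and output. If $x+t$ is even, the plaquette with lower left corner $(x,t)$ carries
$$ \phi^\gamma(U,s,s'):=q^{-1}\big(K(s)\otimes K(s')\big)U \ , $$
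with Haar measure for $U\in U(q^2)$ and Lebesgue measure for $s,s'$. Its lower legs are the inputs and its upper legs are the outputs. The other plaquettes have legs of dimension one. Each site then holds one output $e_i$ and one input $e_j$. We measure it with
$$ m_v(w)(e_i\otimes e_j):=\sqrt q\,w_{ji} \ , \qquad w\in U(q)\textrm{ Haar distributed.} $$

On the cylinder $\Z_N\times[1,t-1]$, the vector $\Psi_\Lambda$ is $q^{-N/2}$ times the product of $t$ layers of gates and of matrices $K$, with the $w$'s inserted between the layers. By invariance of Haar measure, each $w$ can be absorbed in the next gate. So $\psi_\Lambda$ has the law of the state at time $t$ of a chain which starts maximally entangled with a reference copy.

\medskip

{\bf Results:}
Write $\chi_\gamma$ and $\xi(\gamma)$ for the crossing function and the correlation length of this network.

\begin{thm}[Monitored chain]
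\label{thm:chain}
Let $q\geq2$. The set of rates $\gamma\geq0$ at which the network is not collapsed is compact and contains $0$. Let $\gamma_c$ be its largest element.
\begin{itemize}
\item Let $\gamma>\gamma_c$. Then $\xi=\xi(\gamma)$ is finite. For integers $N,t\geq C(1+\xi)$ and every initial state, the largest eigenvalue of $\rho_t$ satisfies
\begin{align}
\label{eq:chainpure}
\E\big[1-\lambda_1(\rho_t)\big]\leq CNe^{-ct/(1+\xi)} \ .
\end{align}
If the initial state is a pure product state, every arc has mean entanglement entropy at most $C(1+\xi)\log q$ at these times.
\item At $\gamma_c$, we have $\chi_{\gamma_c}(L)>\delta$ for all $L\geq1$.
\item For $\gamma>\gamma_c$, we have
$$ 1+\xi(\gamma)\geq\frac{c}{\|O\|\,(\sqrt\gamma-\sqrt{\gamma_c})} \ . $$
\item If $q\geq19$, then $\gamma_c>0$, and so $\liminf_{\gamma\downarrow\gamma_c}(\gamma-\gamma_c)\,\xi(\gamma)>0$.
\end{itemize}
\end{thm}

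For $q<19$, the positivity of $\gamma_c$ is expected but is not proved here. Note also that $w$ may be taken uniform among the $q^2$ Weyl operators. The construction then applies to any law of the gates which is invariant under multiplication by one-site Weyl operators, such as uniform Clifford gates. It also applies to any one-site family of Kraus operators, such as projective measurements performed with probability $p$. Theorem \ref{thm:main} and Corollary \ref{cor:stable} therefore cover these models as well.

\subsection{Proof of Theorem \ref{thm:chain}}

\subsubsection{Consequences of collapse}
Suppose that the network is collapsed, and take $L$ as in \eqref{eq:Lxi}. For the maximally mixed initial state, \eqref{eq:chainpure} follows from \eqref{eq:pure} and (D4).

For another initial state $\varrho$, apply to the reference the Kraus operators $q^{N/2}(\mathbf w\varrho^{1/2})^{\mathsf T}$, where $\mathbf w$ is a product of one-site Haar unitaries. They define a measurement, since the mean of $\mathbf w\varrho\mathbf w^*$ is $q^{-N}$ times the identity. After absorbing $\mathbf w$ in the first gates, we obtain the chain started from $\varrho$. The function $1-\lambda_1$ is concave, so \eqref{eq:chainpure} is preserved.

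If $\varrho$ is a pure product state, this measurement acts site by site and leaves the reference in a product state. By concavity of $S$, local measurements do not increase the mean entanglement entropy. So the area law follows from \eqref{eq:area}.

\subsubsection{The critical rate}
At $\gamma=0$ the evolution is unitary and \eqref{eq:chainpure} fails for large $N=t$. So the network is not collapsed.

Let $o_1,\dots,o_q$ be the eigenvalues of $O$. A Gaussian integral gives
$$ \langle\phi^\gamma,\phi^{\gamma'}\rangle=\Big(\frac1q\sum_ie^{-o_i^2(\sqrt\gamma-\sqrt{\gamma'})^2/2}\Big)^2 \ , $$
and hence
\begin{align}
\label{eq:gammalip}
\|\phi^\gamma-\phi^{\gamma'}\|\leq\sqrt2\,\|O\|\,\big|\sqrt\gamma-\sqrt{\gamma'}\big| \ .
\end{align}
By Corollary \ref{cor:stable}, the set of collapsed rates is open.

To see that it contains all large $\gamma$, multiply $K(s)$ by the eigenprojector of $O$ for which $2\sqrt\gamma\,o_i$ is closest to $s$. Let $\widetilde\phi^\gamma$ be the resulting plaquette vector, normalized. The $o_i$ are distinct, so $\|\phi^\gamma-\widetilde\phi^\gamma\|\to0$ as $\gamma\to\infty$. For each record, $\widetilde\phi^\gamma$ is the product of a vector on the two inputs and of one vector on each output. Every $\Psi_\Lambda$ of the modified network is therefore a product over the pairs $\{(x,t),(x+1,t)\}$ with $x+t$ even. No such pair meets both shores of a strip, so the modified crossing function vanishes. By \eqref{eq:lip}, $\chi_\gamma(1)\leq\delta$ for large $\gamma$.

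This proves compactness and the first item. The second item follows from Remark \ref{rmk:expl}, and the third from Corollary \ref{cor:stable} and \eqref{eq:gammalip}. The fourth follows from the next lemma, which contradicts \eqref{eq:chainpure} because $\lambda_1(\rho)\leq\|\rho\|_2$. \qed

\subsection{An estimate at weak noise}

The argument below adapts the domain wall method of \cite{MHM} to our model.

\begin{lemma}
Let $q\geq19$ and let $\gamma$ be small enough. For the maximally mixed initial state, $\E\|\rho_t\|_2\to0$ as $t=N\to\infty$.
\end{lemma}
\begin{proof}
We now regard the wires of the circuit as states and the gates as measurements. A wire from the reference to a first gate carries a maximally entangled state. Every other wire carries the normalized vector of $K(s)$, where the $s$ are independent with density $q^{-1}\tr K(s)^2$. A gate $g$ applies the form $e_i\otimes e_j\mapsto qU_{ji}$ to the ends of its four wires. Let $\Mc_g$ be the corresponding map from operators to functions of $U$. Apply all the $\Mc_g$ and trace out the chain. This leaves an operator $X\geq0$ on the reference. Its trace is the Born weight, and $X/\tr X$ has the spectrum of $\rho_t$. Thus $\E\|\rho_t\|_2$ is the mean of $\|X\|_2$ over independent $s$ and $U$.

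Let $\pi_w$ be the purity of one end of the wire $w$. Its mean tends to $1/q$ as $\gamma\to0$. For $q\geq19$ and small $\gamma$, all these means are therefore bounded by a number $\bar\pi$ such that
$$ \theta:=2\,(16/15)^{1/2}\,\bar\pi^{1/4}<1 \ . $$

Write $\Mc_g=\tr+\Tc_g$. We have $\Mc_g(Y\otimes Y')=q^2\tr(UYU^*Y'^{\mathsf T})$. So $\Tc_g(Y\otimes Y')=0$ if $Y$ or $Y'$ is a multiple of the identity. Schur orthogonality for the adjoint representation of $U(q^2)$ shows that $\Tc_g$, as a map from Hilbert--Schmidt operators to $L^2(dU)$, has squared norm $q^4/(q^4-1)\leq16/15$.

Expand $X$ by giving each gate the sign $+$ for $\Tc_g$ or the sign $-$ for $\tr$. Add a row of fictitious gates with sign $+$ at the reference, and a row with sign $-$ at the top. Join neighbouring gates of each row by a horizontal edge. Together with the wires, these edges triangulate the cylinder. The interfaces between signs are disjoint simple cycles of the dual graph. Those which wind around the cylinder alternate between type $(+,-)$, with $+$ just below, and type $(-,+)$. There is one more of the first type than of the second. Therefore
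$$ X=\sum_\Gamma\big(X_\Gamma^{+-}-X_\Gamma^{-+}\big) \ , $$
where $\Gamma$ runs over the winding simple dual cycles. In each term, the endpoints of the edges crossed by $\Gamma$ have the prescribed signs, and all other gates carry $\Mc_g$. A term is zero if it contradicts the sign of a fictitious gate.

Fix the $s$ and a cycle $\Gamma$ of length $k$, and consider $X_\Gamma^{+-}$. The upper ends of the wires crossed by $\Gamma$ are traced out. So the part above $\Gamma$ factors out as a non-negative function of its own gates, with mean $1$. Below $\Gamma$, apply first the maps $\Mc_g$. They act only on wires which are not crossed, and these are in a pure state. The result is the product of the marginals of the crossed wires and of a positive operator of rank at most one, whose trace has mean $1$. Then apply the maps $\Tc_g$, of which there are at most $k$. Averaging over the gates, we obtain
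$$ \E_U\|X_\Gamma^{+-}\|_2\leq(16/15)^{k/2}\prod_{w\textrm{ crossed}}\pi_w^{1/2} \ . $$
The same bound holds for $X_\Gamma^{-+}$. There, the part below $\Gamma$ factors out as a positive operator with mean trace $1$. Above $\Gamma$, we write the trace over the chain as a sum over a basis. Each basis vector again gives an operator of rank at most one, and their mean traces add up to $1$.

Each triangle has exactly one horizontal edge, so $\Gamma$ crosses at least $k/2$ wires. A winding cycle has length $k\geq N$, and there are at most $3N(t+1)2^k$ cycles of length $k$. Averaging over the independent $s$ gives
$$ \E\|\rho_t\|_2\leq6N(t+1)\sum_{k\geq N}\theta^k \ , $$
which tends to $0$ as $t=N\to\infty$.
\end{proof}

\end{document}
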